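# Character sheaves on symmetric spaces as module functors

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be a connected reductive group over an algebraic closure of a finite field of characteristic $p$, and let $B=TU$ be a Borel subgroup. A closed subgroup of $G$ is *spherical* if it has finitely many orbits on $G/B$. The main examples are the symmetric subgroups, that is, the open subgroups of the fixed point group of an involution ($p\ne2$).

Let $H,H'$ be spherical. Convolving simple monodromic perverse sheaves on $H\backslash G/U$ and $U\backslash G/H'$ and decomposing the result, one obtains the *character sheaves* on $H\backslash G/H'$ (see 2.1). For $H=H'$ symmetric they go back to Ginzburg [Gi] and Grojnowski [Gr]. Two basic problems are to classify them, and to decide whether their characteristic functions over a finite field form a basis of the invariant functions.

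For the diagonal subgroup of $G\times G$ these are the character sheaves of $G$, and both problems were solved by Lusztig [L1], [L2]. Beyond this case, as far as we know, complete answers were available only for special symmetric spaces, the best understood being $GL_{2m}/Sp_{2m}$; see [Gr], [He], [SS]. Vilonen and Xue [VX] classified the analogous objects on the tangent space for classical symmetric pairs. The Morita theory of [BN], [BGO], [GRV] relates derived categories of sheaves on $G$-spaces to modules over Hecke categories, but does not list the simple perverse objects.

We solve both problems for all $G,H,H',p$. The method is that of Lusztig's paper [L4], which was preceded by [BFO2] and [L3]. There, truncated convolution attaches a semisimple monoidal category $\mathcal C$ to each two-sided cell $\mathbf c$ of the monodromic Hecke algebra, and the centre of $\mathcal C$ classifies the character sheaves of $G$ belonging to $\mathbf c$. We attach to $H$ a semisimple $\mathcal C$-module category $\mathcal M(H)$ and prove the following.

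(a) *Each character sheaf on $H\backslash G/H'$ belongs to a unique two-sided cell. Those belonging to $\mathbf c$ are in canonical bijection with the simple $\mathcal C$-module functors $\mathcal M(H')\to\mathcal M(H)$* (Theorem 6.1).

(b) *If $G,H,H'$ are defined over $\mathbf F_q$, with $q$ arbitrary, the characteristic functions of the Frobenius stable character sheaves form a basis of the $G(\mathbf F_q)$-invariant functions on $(G/H\times G/H')(\mathbf F_q)$* (Theorem 6.4).

**0.2. Notation.** Sheaves are $\bar{\mathbf Q}_l$-sheaves, $l\ne p$; on stacks we use the operations of [LO]. We write $L^j$ for the $j$-th perverse cohomology sheaf, $L\langle i\rangle$ for $L[i](i/2)$, $gr_i$ for the part of weight $i$, and $\mathfrak D$ for Verdier duality. A simple perverse sheaf *occurs* in $L$ if it is a composition factor of some $L^j$. Weights are taken over a sufficiently large finite field. Tate twists are omitted when they play no role.

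Let $W$ be the Weyl group. Fix $n\ge1$ prime to $p$ and set
$$T_n=\{t\in T;\ t^n=1\},\qquad \mathfrak s=\operatorname{Hom}(T_n,\bar{\mathbf Q}_l^*),\qquad \tilde B=\{(b,t)\in B\times T;\ b\in t^nU\}.$$
Except in 6.4, the letters $H,H',H''$ denote algebraic groups given as finite étale coverings of spherical subgroups of $G$. The group $\tilde B$ is one of these.

**0.3.** Section 1 sets up convolution. In Section 2 we attach cells to character sheaves and bound the degrees of a convolution. In Section 3 we show that every character sheaf occurs in the extreme degree, and we prove an adjunction for truncated convolution.

The corresponding steps of [L4] use multiplicity and orthogonality formulas which are special to the group case. We replace them by the inequality 2.5(b) and by the hard Lefschetz argument in 3.1. The hard Lefschetz theorem was used earlier in connection with duality in $\mathcal C$; see [L4, 2.25], [EW].

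Section 4 introduces $\mathcal M(H)$. The underlying Hecke modules come from [LV], [MS]; see [Da] for a recent application to distinguished representations. The passage from modules over Soergel bimodules to modules over $\mathcal C$ is studied in [MMMTZ]. Section 5 prepares the proof of 0.1(b), and Section 6 contains the theorems.

## Contents

1. Convolution on double coset spaces.
2. Character sheaves and two-sided cells.
3. Truncated convolution.
4. The module categories $\mathcal M(H)$.
5. The action of the character sheaves of $G$.
6. The main results.

## 1. Convolution on double coset spaces

**1.1.** Let $\mathcal D(H,H')$ be the bounded constructible derived category of the stack
$$H\backslash G/H'=(pt/H)\times_{pt/G}(pt/H').$$
Perversity, weights and $\mathfrak D$ are normalized to agree with those on $G$ under inverse image. Let $p_{ij}$ be the projections from the fibre product of $pt/H$, $pt/H'$, $pt/H''$ over $pt/G$. For $L\in\mathcal D(H,H')$, $L'\in\mathcal D(H',H'')$ we set
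$$L*L'=p_{13!}\bigl(p_{12}^*L\otimes\bar{\mathbf Q}_l\langle\dim B-2\dim H'\rangle\otimes p_{23}^*L'\bigr)\in\mathcal D(H,H'').$$
This product is associative and satisfies the pentagon axiom. It has units $1_H\in\mathcal D(H,H)$, the direct images of $\bar{\mathbf Q}_l\langle2\dim H-\dim B\rangle$ under the diagonal. By [BBD, 5.1.14], if $L,L'$ have weights $\le i$, $\le i'$, then $L*L'$ has weights $\le i+i'$.

Let $L^\dagger\in\mathcal D(H',H)$ be the inverse image of $L$ under $g\mapsto g^{-1}$, and let $L^\vee=\mathfrak D(L^\dagger)$. We have $(L*L')^\dagger=L'^\dagger*L^\dagger$.

**1.2.** Since $H\times\tilde B$ has finitely many orbits on $G$, the category $\mathcal D(H,\tilde B)$ contains only finitely many simple perverse sheaves. Each comes from a local system with finite monodromy, hence has a pure structure of weight $0$.

Choose a character of $B$ which defines an ample line bundle on $G/B$. Its Chern class gives a morphism $\xi:1_{\tilde B}\to1_{\tilde B}[2]$. Inserting it in the middle, we obtain $\xi:M*P\to M*P[2]$, natural in $M\in\mathcal D(H,\tilde B)$ and $P\in\mathcal D(\tilde B,H')$.

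(a) *Let $M,P$ be perverse and pure of weight $0$. Then $M*P$ is pure of weight $0$ and, without mixed structure, is a direct sum of shifts of simple perverse sheaves. For $j\ge0$ the map $\xi^j:(M*P)^{-j}\to(M*P)^j$ is an isomorphism.*

Indeed, the $T_n$-invariant part of $M\boxtimes P\langle-\dim B\rangle$ descends to a pure perverse sheaf on $G\times^BG$, and $M*P$ is its direct image under the projective morphism $G\times^BG\to G$. Now apply [BBD, 5.3.8, 5.4.5, 5.4.10], in the equivariant form given in [Su].

**1.3.** Let $N\in\mathcal D(H',\tilde B)$. We prove:

(a) *There are morphisms $\epsilon:N^\vee*N\to1_{\tilde B}$ and $\eta:1_{H'}\to N*N^\vee$ satisfying the triangle identities. Consequently*
$$\operatorname{Hom}(K*N,M)=\operatorname{Hom}(K,M*N^\vee),\qquad \operatorname{Hom}(N^\vee*K',P)=\operatorname{Hom}(K',N*P)$$
*whenever the terms are defined.*

Use the projections of 1.1 with $H''=\tilde B$. The map $p_{13}$ is smooth of relative dimension $\dim G-\dim H'$. Hence the right adjoint of $K\mapsto K*N$ is
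$$M\mapsto p_{12*}R\mathcal Hom(p_{23}^*N,p_{13}^*M)\langle2\dim G-\dim B\rangle.$$
The map $(p_{13},p_{23})$ is a base change of the diagonal of $pt/\tilde B$, so it is smooth. By the Künneth formula, evaluation induces an isomorphism
$$p_{13}^*M\otimes p_{23}^*\mathfrak DN\langle-2\dim G\rangle\xrightarrow{\sim}R\mathcal Hom(p_{23}^*N,p_{13}^*M).$$
The map $p_{12}$ is a finite gerbe followed by a $G/B$-bundle, so $p_{12*}=p_{12!}$. Thus the right adjoint is $M\mapsto M*N^\vee$.

The counit $M*N^\vee*N\to M$ is obtained by restricting to the diagonal of the two factors $pt/\tilde B$, evaluating $\mathfrak DN$ on $N$, and applying the trace map of $p_{13}$. By the projection formula it equals $M*\epsilon$, where $\epsilon$ is the counit for $M=1_{\tilde B}$. Therefore $f\mapsto(M*\epsilon)(f*N)$ is a bijection $\operatorname{Hom}(K,M*N^\vee)\to\operatorname{Hom}(K*N,M)$ for every $H$.

Taking $K=1_{H'}$, $M=N$, define $\eta$ to be the morphism corresponding to the identity of $N$. This gives one triangle identity. The other holds because $(\epsilon*N^\vee)(N^\vee*\eta)$ and the identity of $N^\vee$ both correspond to $\epsilon$.

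**1.4.** We recall what is needed from [L4, 1.9, 1.11, 2.16, 2.24, 4.7, 4.8]. The simple perverse sheaves in $\mathcal D(\tilde B,\tilde B)$ are the $L_x$, $x=w\cdot\lambda\in W\times\mathfrak s$, and $1_{\tilde B}=\bigoplus_\lambda L_{1\cdot\lambda}$.

The preorder $\preceq$ is generated by the relations $z\preceq x$, $z\preceq y$ whenever $L_z$ occurs in $L_x*L_y$. Its equivalence classes are the two-sided cells. Comparable elements have $W$-conjugate components $\lambda$. Each cell $\mathbf c$ has an invariant $a=a(\mathbf c)\in\mathbf N$ with the following properties.

(a) *If $z\in\mathbf c$ and $L_z$ occurs in $(L_x*L_y)^j$, then $|j|\le a$.*

(b) *Let $\mathcal C$ be the category of direct sums of the $L_x$, $x\in\mathbf c$. For $L,L'\in\mathcal C$ let $L\circledast L'$ be the largest summand of $(L*L')^a$ lying in $\mathcal C$. Then $\mathcal C$ is a rigid monoidal category, with a unit object $\mathbf 1\cong\mathbf 1^\vee$.*

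In [L4] one integrates over $G/U$ instead of $G/B$. This introduces a factor $H_c^*(T)$, which disappears on truncation by [L4, 2.15(b), 2.22(a)].

The operation $\dagger$ permutes the cells, preserving $\preceq$ and $a$ [L4, 1.14, 2.2]. So any statement proved below for all cells has a *mirror* statement, in which the order of the factors is reversed.

## 2. Character sheaves and two-sided cells

**2.1.** A *character sheaf of level $n$* on $H\backslash G/H'$ is a simple perverse sheaf which occurs in $M*P$ for some simple perverse sheaves $M\in\mathcal D(H,\tilde B)$, $P\in\mathcal D(\tilde B,H')$. There are finitely many of them. If $n$ divides $n'$, a character sheaf of level $n$ is also of level $n'$. A *character sheaf* is one of some level. Until 6.3 we work with a fixed level, enlarging it when necessary. If $H$ or $H'$ is $\tilde B$, every simple perverse sheaf is a character sheaf.

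Let $I$ be a set of cells which is closed downwards for $\preceq$. Let $S_I(H,H')$ be the set of simple perverse sheaves occurring in some $M*L_x*P$, with $M,P$ simple and with the cell of $x$ in $I$. Let $\mathcal D_I(H,H')$ consist of the complexes in which only members of $S_I(H,H')$ occur. Clearly $S_I(\tilde B,\tilde B)$ consists of the $L_x$ with cell in $I$.

(a) *A convolution lies in $\mathcal D_I$ as soon as one of its factors does.*

It suffices to consider $K*L$ with $K\in S_I$ and $L$ arbitrary. By 1.2(a), a shift of $K$ is a summand of some $M*L_x*P$ as above. So a shift of $K*L$ is a summand of $M*L_x*(P*L)$. Since $P*L$ is a successive extension of shifts of simple perverse sheaves, (a) follows.

**2.2.** We prove:

(a) *For each character sheaf $K$ there is a unique cell $\mathbf c_K$ such that $K\in S_I$ if and only if $\mathbf c_K\in I$.*

Each $S_I$ is the union of the sets $S_{\preceq\mathbf c}$, $\mathbf c\in I$. So it suffices to show that $S_I\cap S_{I'}\subset S_{I\cap I'}$.

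Let $K$ be a summand of $M*N^\vee[j]$. By 1.3(a), its inclusion factors through the unit $K\to K*N*N^\vee$, and also through the unit $K\to M*M^\vee*K$. Hence both units have left inverses, and $K$ is a summand of
$$M*(M^\vee*K*N)*N^\vee.$$
If $K\in S_I\cap S_{I'}$, then by 2.1(a) the middle factor lies in
$$\mathcal D_I(\tilde B,\tilde B)\cap\mathcal D_{I'}(\tilde B,\tilde B)=\mathcal D_{I\cap I'}(\tilde B,\tilde B).$$
Another application of 2.1(a) gives $K\in S_{I\cap I'}$, as required.

If $N\in\mathcal D(H,\tilde B)$ is simple, then $N$ and $N^\vee$ have the same cell. Indeed, $N$ is a summand of $N*N^\vee*N$, and $N^\vee$ is a summand of $N^\vee*N*N^\vee$.

**2.3.** From now on we fix a cell $\mathbf c$ and put $a=a(\mathbf c)$. Let $\mathcal C(H,H')$ be the category of direct sums of character sheaves with cell $\mathbf c$. Thus $\mathcal C(\tilde B,\tilde B)=\mathcal C$. Consider the Verdier quotient
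$$\bar{\mathcal D}(H,H')=\mathcal D_{\preceq\mathbf c}(H,H')/\mathcal D_{\prec\mathbf c}(H,H').$$
By 2.1(a), convolution and the adjunctions 1.3(a) pass to these quotients.

The perverse $t$-structure also passes to $\bar{\mathcal D}$. To see this, represent a morphism by $X\leftarrow X'\to Y$, where the first arrow has cone in $\mathcal D_{\prec\mathbf c}$. If $X$ lies in degrees $\le0$, we may replace $X'$ by $\tau_{\le0}X'$. The morphism is then zero if $Y$ lies in degrees $\ge1$, and both arrows factor through $X'^0$ if $X,Y$ are perverse.

This also shows that the heart $\bar{\mathcal A}(H,H')$ is the Serre quotient of the corresponding categories of perverse sheaves. We identify $\mathcal C(H,H')$ with the category of semisimple objects of $\bar{\mathcal A}(H,H')$.

**2.4.** Let $b(H,H')$ be the least integer $b\ge0$ such that $M*N^\vee\in\bar{\mathcal D}^{[-b,b]}$ for all $M\in\mathcal C(H,\tilde B)$, $N\in\mathcal C(H',\tilde B)$.

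(a) *Let $b\ge b(H,H')$, $K\in\bar{\mathcal A}(H,H')$, $N\in\mathcal C(H',\tilde B)$, $M\in\bar{\mathcal A}(H,\tilde B)$. Then $K*N\in\bar{\mathcal D}^{\le b}$ and*
$$\operatorname{Hom}_{\bar{\mathcal A}}((K*N)^b,M)=\operatorname{Hom}_{\bar{\mathcal A}}(K,(M*N^\vee)^{-b}).$$

Indeed, $M\mapsto M*N^\vee[-b]$ is left $t$-exact on $\bar{\mathcal D}$, as one checks on simple objects. Its left adjoint $K\mapsto K*N[b]$ is therefore right $t$-exact, and the induced functors between the hearts are adjoint.

**2.5.** We prove:

(a) $b(H,H')\le a$.

The main step is the inequality

(b) $2b(H,H')\le b(H,\tilde B)+b(\tilde B,H')$.

Put $b=b(H,H')$; we may assume that $b>0$. By 1.2(a) there are $M,N$ as in the definition of $b$ and a simple $K\in\mathcal C(H,H')$ which occurs in both $(M*N^\vee)^b$ and $(M*N^\vee)^{-b}$. The second occurrence and 2.4(a) give $(K*N)^b\ne0$ in $\bar{\mathcal A}$. The first shows that $K*N[-b]$ is a summand of $M*N^\vee*N$. Hence
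$$(M*N^\vee*N)^{2b}\ne0\quad\text{in }\bar{\mathcal A}.$$

On the other hand, 2.4(a) applied to the pair $(\tilde B,H')$ gives $N^\vee*N\in\bar{\mathcal D}^{\le b(\tilde B,H')}$. Convolution with $M$ raises degrees by at most $b(H,\tilde B)$. This proves (b).

By 1.4(a) we have $b(\tilde B,\tilde B)\le a$. Taking $H'=\tilde B$ in (b) gives $b(H,\tilde B)\le a$, and taking $H=\tilde B$ gives $b(\tilde B,H')\le a$. Now (b) implies (a).

## 3. Truncated convolution

**3.1.** For $M\in\mathcal C(H,\tilde B)$ and $P\in\mathcal C(\tilde B,H')$, let $M\circledast P$ be the largest summand of $(M*P)^a$ lying in $\mathcal C(H,H')$.

Fix $N\in\mathcal C(H',\tilde B)$ and put
$$\theta=\xi^a\eta:1_{H'}\to N*N^\vee[2a].$$
We say that $K\in\mathcal D(H,H')$ is *$N$-split* if $K*\theta:K\to K*N*N^\vee[2a]$ has a left inverse. This property passes from $K$ to its shifts, to its direct summands, and to $L*K$ for any $L$. We prove:

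(a) *A simple object $K$ of $\mathcal C(H,H')$ is $N$-split if and only if it occurs in $M\circledast N^\vee$ for some $M\in\mathcal C(H,\tilde B)$.*

Assume that $K$ occurs in $M\circledast N^\vee$. By 1.2(a) there is an inclusion of a direct summand $i:K\to M*N^\vee[-a]$. By 1.3(a) we have $i=(f*N^\vee)(K*\eta)$ for some $f:K*N\to M[-a]$. The naturality of $\xi$ gives
$$(f*N^\vee)(K*\theta)=\xi^ai:K\to M*N^\vee[a].$$
By the hard Lefschetz theorem this morphism is injective on the $0$-th perverse cohomology. Its target is a direct sum of shifts of simple perverse sheaves, so it has a left inverse. Hence $K*\theta$ has one too.

Conversely, if $K$ is $N$-split, it occurs in $(K*N*N^\vee)^{2a}$. By 2.4(a) and 2.5(a), this object equals $((K*N)^a*N^\vee)^a$ in $\bar{\mathcal A}$. The functor $X\mapsto(X*N^\vee)^a$ is right exact on $\bar{\mathcal A}$. So $K$ occurs in $M\circledast N^\vee$ for some composition factor $M$ of $(K*N)^a$ in $\bar{\mathcal A}$. This proves (a).

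**3.2.** We deduce:

(a) *Every simple $K\in\mathcal C(H,H')$ occurs in $M\circledast N^\vee$ for some $M\in\mathcal C(H,\tilde B)$, $N\in\mathcal C(H',\tilde B)$.*

By the definition of $S_{\preceq\mathbf c}$, the sheaf $K$ occurs in $M_1*P$ for some simple $M_1$ and some $P\in S_{\preceq\mathbf c}(\tilde B,H')$. The cell of $P$ is $\mathbf c$, by 2.1(a). In view of 3.1, it suffices to show that $P$ is $N$-split for some $N$.

If $H'=\tilde B$, then $P\cong\mathbf 1\circledast P$, so $P$ is $P^\vee$-split by 3.1(a). This proves (a) when $H'=\tilde B$. The mirror statement is (a) for $H=\tilde B$. For general $H'$ we apply that case to $P$ and use 3.1(a) once more.

(b) *For $K\in\bar{\mathcal A}(H,H')$, $K'\in\bar{\mathcal A}(H',H'')$ we have $K*K'\in\bar{\mathcal D}^{\le a}$.*

We may assume that $K'$ is simple. By (a), $K'[-a]$ is a summand of some $M*N^\vee$ with $M,N$ of cell $\mathbf c$. By 2.4(a) and 2.5(a), $(K*M)*N^\vee$ lies in $\bar{\mathcal D}^{\le2a}$. This gives (b).

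**3.3.** We can now follow [L4, 2.24]. By 3.2(b), the product
$$X\circ X'=(X*X'\langle a\rangle)^0$$
on the categories $\bar{\mathcal A}$ is right exact in each variable. It inherits associativity and the pentagon axiom from $*$. (The shift $\langle a\rangle$ is absorbed in the middle factor of the formula in 1.1.)

The image in $\bar{\mathcal A}$ of a mixed perverse sheaf carries a Frobenius structure and a weight filtration. The space of morphisms in $\bar{\mathcal A}$ from a pure object of weight $i$ to one of weight $i'$ is pure of weight $i'-i$. Hence morphisms commuting with Frobenius are strictly compatible with the weight filtrations. If $X,X'$ have weights $\le0$, the weight estimate in 1.1 and right exactness give

(a) $gr_0(X\circ X')=gr_0(gr_0X\circ gr_0X')$.

Let $K\in\mathcal C(H,H')$, $K'\in\mathcal C(H',H'')$. By 1.2(a) they have pure structures of weight $0$. Define their *truncated convolution* by
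$$K\circledast K'=gr_0(K\circ K')\in\mathcal C(H,H'').$$
For $H'=\tilde B$ this agrees with 3.1.

To see that the definition is independent of the pure structures, write $K=\bigoplus_S\operatorname{Hom}(S,K)\otimes S$ with $S$ simple of weight $0$, and similarly for $K'$. The multiplicity spaces are pure of weight $0$, so the weight filtration of $K\circ K'$ is induced by those of the $S\circ S'$. This also shows that $\circledast$ is a bifunctor.

By (a), every bracketing of $K_1\circledast\dots\circledast K_r$ is identified with $gr_0(K_1\circ\dots\circ K_r)$. Thus $\circledast$ has associativity isomorphisms which satisfy the pentagon axiom.

**3.4.** Let $K\in\mathcal C(H,H')$, $M\in\mathcal C(H,\tilde B)$, $N\in\mathcal C(H',\tilde B)$. We prove:

(a) $\operatorname{Hom}(K\circledast N,M)\cong\operatorname{Hom}(K,M\circledast N^\vee)$.

Give $K,M,N$ pure structures of weight $0$. By 2.4(a) with $b=a$ we have an isomorphism compatible with Frobenius,
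$$\operatorname{Hom}_{\bar{\mathcal A}}((K*N)^a,M)=\operatorname{Hom}(K,(M*N^\vee)^{-a}).$$
By 1.2(a), the right side is pure of weight $-a$ and is isomorphic to $\operatorname{Hom}(K,M\circledast N^\vee)$.

Let $X$ be the part of $(K*N)^a$ of weights $<a$. The space $\operatorname{Hom}_{\bar{\mathcal A}}(X,M)$ has weights $>-a$, so the restriction map to it from the left side is zero. Hence the left side is $\operatorname{Hom}(K\circledast N,M)$, and (a) follows.

The mirror statement, for $K'\in\mathcal C(H',H)$ and $P\in\mathcal C(\tilde B,H)$, is

(b) $\operatorname{Hom}(N^\vee\circledast K',P)\cong\operatorname{Hom}(K',N\circledast P)$.

## 4. The module categories $\mathcal M(H)$

**4.1.** Put $\mathcal M(H)=\mathcal C(H,\tilde B)$.

(a) *Truncated convolution makes $\mathcal M(H)$ a right $\mathcal C$-module category.*

By 3.3 and [EGNO, §7.1], we need only check that $M\mapsto M\circledast\mathbf 1$ is an equivalence. Its matrix $E$ in the basis of simple objects is idempotent and has entries in $\mathbf N$. It is symmetric by 3.4(a). The equations $E_{MM}=\sum_{M'}E_{MM'}^2$ then force $E$ to be diagonal.

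Now $E$ fixes the class of each $M'\circledast L$ with $L\in\mathcal C$, and by 3.2(a) every simple object occurs in such a product. So $E$ is the identity matrix.

**4.2.** For simple $M,M'\in\mathcal D(H,\tilde B)$, write $M'\preceq M$ if $M'$ occurs in some $M*L_x$. The equivalence classes of this preorder are called *$H$-cells*. For $H$ symmetric and $n=1$ they are the cells of the $W$-graph of [LV], that is, the Harish-Chandra cells. By 2.1(a), all members of an $H$-cell have the same two-sided cell.

(a) *The $H$-cells with two-sided cell $\mathbf c$ are the sets of simple objects of the indecomposable summands of the module category $\mathcal M(H)$.*

If $M'$ occurs in $M\circledast L$, then $M$ occurs in $M'\circledast L^\vee$ by 3.4(a). So $M,M'$ lie in the same $H$-cell.

For the converse we argue in the mirror form. Let $P,P'\in\mathcal C(\tilde B,H)$ be simple, with $P'$ occurring in $L_x*P$. By the mirror of 4.1(a) we have $P\cong\mathbf 1\circledast P$, so $P$ is $P^\vee$-split. Then $P'$ is also $P^\vee$-split, and by 3.1(a) it occurs in $L\circledast P$ for some $L\in\mathcal C$. This proves (a).

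Taking $H=\tilde B$ and using both forms of the argument, we see that $\mathcal C$ is an indecomposable multifusion category.

**4.3.** Let $\mathcal M,\mathcal M'$ be semisimple $\mathcal C$-module categories with finitely many simple objects. Write $\operatorname{Fun}_{\mathcal C}(\mathcal M',\mathcal M)$ for the category of linear module functors. We use three general facts about multifusion categories; see [ENO, §2] and [EGNO, Ch. 7].

(a) *The category $\operatorname{Fun}_{\mathcal C}(\mathcal M',\mathcal M)$ is semisimple.*

(b) *The right adjoint of a module functor is a module functor, and the unit and counit are morphisms of module functors.*

(c) *Evaluation at $\mathbf 1$ is an equivalence $\operatorname{Fun}_{\mathcal C}(\mathcal C,\mathcal M)\to\mathcal M$.*

## 5. The action of the character sheaves of $G$

**5.1.** The *order* of a character sheaf $K$ is the order of $\lambda$ for any $w\cdot\lambda\in\mathbf c_K$. Suppose that $K$ occurs in $M*P$ with $M,P$ simple. We have $M=M*L_{1\cdot\lambda}$ for a unique $\lambda$, so $\mathbf c_K\preceq1\cdot\lambda$. Thus the order of $K$ is that of the character by which $T_n$ acts on $M$. It is independent of the level. A character sheaf of order $d$ has level $d$, so there are finitely many of each order.

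Let $x=w\cdot\lambda$ with $w(\lambda)=\lambda$. Then $L_x$ is equivariant under conjugation by $B$. Its inverse image under $(g,z)\mapsto g^{-1}zg$ descends to $G/B\times G$; let $R_x$ be the direct image on $G$. The complexes $R_x$ are semisimple, and the simple perverse sheaves occurring in them are the character sheaves of $G$ [L4, 5.1]. We define the order of such a sheaf to be the order of $\lambda$.

**5.2.** Let $A$ be a conjugation equivariant complex on $G$ and let $K\in\mathcal D(H,H')$. Take the inverse image of $A\boxtimes K$ under $(z,g)\mapsto(z,zg)$, and then its direct image with compact supports under $(z,g)\mapsto g$. This defines $A\star K\in\mathcal D(H,H')$. We have $A\star(L*L')=(A\star L)*L'$.

(a) *If $A$ is a character sheaf of $G$ of order $d$ and $K$ is arbitrary, then only character sheaves of order $d$ occur in $A\star K$.*

We may replace $A$ by $R_x$. Take the inverse image of $L_x\boxtimes K$ under $(g_1,z,g_2)\mapsto(z,g_1zg_2)$, and let $Q$ be its direct image with compact supports under the projection to $(g_1,g_2)$. This is a complex on
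$$(H\backslash G/\tilde B)\times(\tilde B\backslash G/H'),$$
on which each copy of $T_n$ acts by a character of order $d$.

The substitution $g=g_1g_2$ identifies $R_x\star K$ with $p_{13!}(p_{12},p_{23})^*Q$, where the projections refer to $(H,\tilde B,H')$. Since there are finitely many orbits, the simple perverse sheaves occurring in $Q$ are external products $M\boxtimes P$. The functor $p_{13!}(p_{12},p_{23})^*$ takes $M\boxtimes P$ to a shift of $M*P$. Now (a) follows from 5.1.

(b) *If, in addition, $K$ is a character sheaf of order different from $d$, then $A\star K=0$.*

A shift of $K$ is a summand of some $M*L_y*P$ with $y\in\mathbf c_K$. So a shift of $A\star K$ is a summand of $(A\star M)*L_y*P$. By 2.1(a), every sheaf occurring in it has the same order as $K$. Together with (a), this proves (b).

**5.3.** Let $F$ be the Frobenius map of an $\mathbf F_q$-structure on $G$. For a complex $L$ with an isomorphism $F^*L\cong L$, let $\chi_L$ be its characteristic function; $\mathfrak DL$ is given the dual structure. We use the following theorem of Lusztig [L1, §25], which holds in every characteristic by [L2].

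(a) *The functions $\chi_A$, for the $F$-stable character sheaves $A$ of $G$, form a basis of the class functions on $G^F$, and*
$$\sum_{g\in G^F}\chi_A(g)\chi_{\mathfrak DA'}(g)=\delta_{A,A'}\,|G^F|\,q^{-\dim G}.$$

Let $E_d=\bigoplus_AA\otimes(\mathfrak DA)_1$, where $A$ runs over the character sheaves of $G$ of order $d$ and $(\mathfrak DA)_1$ is the stalk at $1$. There is a canonical isomorphism $F^*E_d\cong E_d$, since scalar choices cancel between the two factors. Only the $F^m$-stable $A$ contribute to the trace of $F^m$. Define a class function on $G^{F^m}$ by
$$e_{d,m}=q^{m\dim G}\,|G^{F^m}|^{-1}\,\chi_{E_d,F^m}.$$
Applying (a) to $F^m$, we obtain:

(b) *The finite sum $\sum_de_{d,m}$ is equal to $1$ at the unit element of $G^{F^m}$ and to $0$ elsewhere.*

## 6. The main results

For $K\in\mathcal C(H,H')$ let $\Phi_K:\mathcal M(H')\to\mathcal M(H)$ be the functor $N\mapsto K\circledast N$. By 3.3 it is a module functor, and $\Phi_{K\circledast K'}\cong\Phi_K\Phi_{K'}$ as module functors, compatibly with associativity.

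**Theorem 6.1.** *The functor*
$$\mathcal C(H,H')\to\operatorname{Fun}_{\mathcal C}(\mathcal M(H'),\mathcal M(H)),\qquad K\mapsto\Phi_K,$$
*is an equivalence. It takes truncated convolution to composition of functors.*

Let $N\in\mathcal M(H')$ and $M\in\mathcal M(H)$. By 4.3(b), the right adjoint of $\Phi_{N^\vee}:\mathcal M(H')\to\mathcal C$ is a module functor. By 3.4(b), its value at $\mathbf 1$ is isomorphic to $N$. By 4.3(c), it is therefore isomorphic to $\Phi_N$ as a module functor. Hence for any module functor $\Psi:\mathcal M(H')\to\mathcal M(H)$ we have
$$\operatorname{Hom}(\Psi,\Phi_{M\circledast N^\vee})\cong\operatorname{Hom}(\Psi,\Phi_M\Phi_{N^\vee})\cong\operatorname{Hom}(\Psi\Phi_N,\Phi_M)\cong\operatorname{Hom}(\Psi(N),M).\tag{a}$$
Taking $\Psi=\Phi_K$ and using 3.4(a), we obtain
$$\dim\operatorname{Hom}(\Phi_K,\Phi_{M\circledast N^\vee})=\dim\operatorname{Hom}(K,M\circledast N^\vee).\tag{b}$$

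If $K$ is simple, the right side of (b) is nonzero for some $M,N$, by 3.2(a). Thus $\Phi_K\ne0$. Since $\mathcal C(H,H')$ is semisimple, the functor $K\mapsto\Phi_K$ is faithful. By (b) it is then bijective on morphisms with target $M\circledast N^\vee$. Every simple object is a summand of such a target, so the functor is fully faithful.

Finally, let $\Psi$ be a simple module functor. Choose $N$ with $\Psi(N)\ne0$ and put $M=\Psi(N)$. By (a) and 4.3(a), $\Psi$ is a summand of $\Phi_{M\circledast N^\vee}$. The corresponding idempotent comes from an idempotent endomorphism of $M\circledast N^\vee$, whose image $K$ satisfies $\Phi_K\cong\Psi$. The theorem is proved.

**6.2.** Assume that $\mathcal M(H)\ne0$. By Theorem 6.1, the character sheaves on $H\backslash G/H$ with cell $\mathbf c$ are the simple objects of a multifusion category, namely the dual of $\mathcal C$ with respect to $\mathcal M(H)$. Since $\mathcal C$ is indecomposable, the two categories are Morita equivalent. By [L4, 6.13], the centre of $\mathcal C(H,H)$ is thus the category of character sheaves of $G$ with cell $\mathbf c$, whatever $H$ is.

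For the diagonal subgroup of $G\times G$, the module category is $\mathcal C$ regarded as a bimodule over itself, and its module endofunctors form the centre of $\mathcal C$. In this case Theorem 6.1 gives back the classification of [L4].

**6.3.** By 4.2(a) and Theorem 6.1, each character sheaf with cell $\mathbf c$ determines an $H$-cell $\Omega$ and an $H'$-cell $\Omega'$, both with two-sided cell $\mathbf c$. We describe the sheaves attached to $(\Omega,\Omega')$ in terms of finite groups.

Let $w\cdot\lambda\in\mathbf c$. Assume that the stabilizer of $\lambda$ in $W$ equals the reflection group $W_\lambda$ of [L4, 1.6]; this holds if $\lambda=1$ or if $G$ has connected centre. Then $\mathbf c$ corresponds to a two-sided cell of $W_\lambda$. Let $\Gamma$ be Lusztig's finite group for that cell, and assume that no factor of the cell is one of the three exceptional cells of $E_7,E_8$.

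By [L4, 4.13], [LY] and [BFO1], $\mathcal C$ is Morita equivalent to the category of $\Gamma$-graded vector spaces. By [O], the indecomposable module categories over the latter are given by a subgroup of $\Gamma$ and a class in its second cohomology with values in $\bar{\mathbf Q}_l^*$. Let $(\Gamma_\Omega,\psi_\Omega)$ and $(\Gamma_{\Omega'},\psi_{\Omega'})$ be the data attached to $\Omega,\Omega'$. The description of module functors in [O] now gives:

(a) *The character sheaves attached to $(\Omega,\Omega')$ are indexed by the pairs consisting of a double coset $\Gamma_\Omega\gamma\Gamma_{\Omega'}$ and an irreducible projective representation of $\Gamma_\Omega\cap\gamma\Gamma_{\Omega'}\gamma^{-1}$ with multiplier $\psi_\Omega\cdot({}^\gamma\psi_{\Omega'})^{-1}$.*

We do not tabulate the data $(\Gamma_\Omega,\psi_\Omega)$ for individual symmetric pairs. For general linear groups no tabulation is needed, since $\Gamma=1$.

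(b) *If $G$ is a general linear group, the character sheaves on $H\backslash G/H'$ are in bijection with the pairs $(\Omega,\Omega')$ having the same two-sided cell.*

For example, let $H=H'=GL_r\times GL_s\subset GL_{r+s}$ and $p\ne2$. For $n=1$ the $H$-cells are indexed by the signed Young diagrams of signature $(r,s)$, and the shape determines the two-sided cell [BV]. So the character sheaves of order $1$ are indexed by the ordered pairs of such diagrams with the same shape.

**Theorem 6.4.** *Let $F$ be the Frobenius map of an $\mathbf F_q$-structure on $G$, and let $H,H'$ be $F$-stable spherical subgroups. Put $Y=G/H\times G/H'$, and view the character sheaves of all levels as simple perverse sheaves on $Y$ by means of $G\backslash Y=H\backslash G/H'$. Then the characteristic functions of the $F$-stable character sheaves form a basis of the $G^F$-invariant functions on $Y^F$.*

*If $H,H'$ are connected, this is a basis of the functions on $H^F\backslash G^F/H'^F$.*

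We may take $B,T$ to be $F$-stable. Then $F^*$ permutes the finite set of character sheaves of order $d$. Let $N_{d,m}$ be the number of those which are $F^m$-stable. Let $V_m$ be the space of $G^{F^m}$-invariant functions on $Y^{F^m}$, and let $V_{d,m}$ be the subspace spanned by the characteristic functions of these $N_{d,m}$ sheaves. It suffices to prove, for every $m\ge1$:

(a) $V_m=\bigoplus_dV_{d,m}$;

(b) $\dim V_{d,m}=N_{d,m}$.

Define an operator $\pi_{d,m}$ on $V_m$ by
$$(\pi_{d,m}f)(y,y')=\sum_{g\in G^{F^m}}e_{d,m}(g)f(g^{-1}y,y').$$
Up to a nonzero scalar, this is the effect of $K\mapsto E_d\star K$ on characteristic functions. By 5.3(b) we have $\sum_d\pi_{d,m}=1$.

By Lang's theorem, $V_m$ is spanned by the characteristic functions of the $F^m$-stable equivariant local systems on the $G$-orbits in $Y$, extended by zero. Also, the characteristic function of a complex is a linear combination of those of the $F^m$-stable simple perverse sheaves occurring in it. So 5.2(a) shows that $\pi_{d,m}V_m\subset V_{d,m}$. By 5.2(b), $\pi_{d,m}$ kills $V_{d',m}$ for $d'\ne d$. Thus $\pi_{d,m}$ is a projection onto $V_{d,m}$, and (a) holds.

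We next prove (b) for fixed $d$ and large $m$. Choose $m_0$ such that all character sheaves of order $d$ have pure structures of weight $0$ over $\mathbf F_{q^{m_0}}$. Consider the $m$ with a given value of $r=\gcd(m,m_0)$. For these, $F^m$-stability is the same as $F^r$-stability. For each stable $K$ choose an isomorphism $F^{r*}K\cong K$ whose $(m_0/r)$-th power is the given pure structure.

The space $H_c^j(Y,K\otimes\mathfrak DK')$ is dual to $\operatorname{Ext}^{-j}(K,K')$ and has weights $\le j$. It is zero for $j>0$. For $j=0$ it has dimension $\delta_{K,K'}$ and Frobenius acts trivially on it. After an identification $\bar{\mathbf Q}_l\cong\mathbf C$, the trace formula gives
$$\sum_{y\in Y^{F^m}}\chi_{K,F^m}(y)\,\chi_{\mathfrak DK',F^m}(y)=\delta_{K,K'}+O(q^{-m/2}).$$
Hence the functions $\chi_{K,F^m}$ are linearly independent for large $m$.

To pass to all $m$, consider the variety
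$$Z=\{(g,h,y,y')\in G\times G\times Y;\ ghy=y,\ hy'=y'\}.$$
The dimension of $V_{d,m}$ is the trace of $\pi_{d,m}$. We compute this trace on all functions on $Y^{F^m}$, after composing with the average over $G^{F^m}$. The result is
$$|G^{F^m}|^2\dim V_{d,m}=q^{m\dim G}\sum_{(g,h,y,y')\in Z^{F^m}}\chi_{E_d,F^m}(g).$$
By the trace formula, the right side is a finite linear combination of functions $m\mapsto\alpha^m$ with $\alpha\ne0$. The same is true of $|G^{F^m}|$, and of $N_{d,m}$, which is periodic in $m$. So it is true of
$$m\mapsto|G^{F^m}|^2\,(\dim V_{d,m}-N_{d,m}).$$
This function vanishes for all large $m$. By the Vandermonde determinant it vanishes for all $m\ge1$. This proves (b) and the theorem.
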